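# KAM tori of point vortices persist in the two-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nondegenerate Diophantine invariant torus of the $N$-point-vortex system can be desingularized into an exact quasi-periodic solution of the Euler equations. The solution consists of $N$ small analytic vortex patches that follow the point vortices for all time, with the same circulations and frequencies. No symmetry is assumed. In the plane, the theorem applies to a set of configurations of positive measure for every $N\ge2$ and all nonzero circulations with nonzero sum. It also applies to almost every configuration of three vortices of the same sign.

## 1. Introduction

Let $\mathcal U$ be the plane, a half-plane, or a smooth bounded simply connected domain, with Green function $G(x,y)=\frac1{2\pi}\log|x-y|+g(x,y)$. Let $J$ be the rotation by $\pi/2$, and write $a\wedge b=Ja\cdot b$. The Euler equations for the vorticity $\zeta$ are
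$$\partial_t\zeta+u\cdot\nabla\zeta=0,\qquad u=J\nabla\psi,\qquad \psi(x)=\int G(x,y)\zeta(y)\,dy .$$
Put $G_{km}=G$ for $k\ne m$ and $G_{kk}=g$. Point vortices with circulations $\Gamma_1,\dots,\Gamma_N\neq0$ move by
$$\dot z_k=\sum_m\Gamma_mJ\nabla_xG_{km}(z_k,z_m).\tag{1.1}$$
This system has Hamiltonian $H=\frac12\sum_{k,m}\Gamma_k\Gamma_mG_{km}(z_k,z_m)$ and symplectic form $\Omega(\xi,\tilde\xi)=\sum_k\Gamma_k\,\xi_k\wedge\tilde\xi_k$.

Khanin [Kh] proved that the planar system has a positive measure set of quasi-periodic motions; see also Lim [Li]. We ask whether Euler flows with bounded vorticity realize such motions for all time.

### Previous results

*Finite times.* Vorticity concentrated at scale $\varepsilon$ follows (1.1) for times of order $|\log\varepsilon|$ [MP, BM]. Longer finite times are known under further hypotheses, for instance for nearly circular vortices [Me].

*Special motions for all time.* Relative equilibria have been desingularized [HM, HW]. There are also global results for vortices that separate to infinity [Zb, DPMP], and for one or two vortices trapped near a strict minimum of the Kirchhoff–Routh function [CW].

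*Periodic motions.* Hassainia, Hmidi and Masmoudi [HHM] desingularized the symmetric leapfrogging quartet. Their method was extended to one vortex in a bounded domain [HHR1] and to leapfrogging rings [GHH]. Periodic solutions near a symmetric dipole are constructed in [FHM]. The planar results involve one frequency and one unknown contour.

*Quasi-periodic Euler flows.* The known quasi-periodic patches are small oscillations of an ellipse, a disc or an annulus [BHM, HR, HHR2]. Other examples are assembled from pieces that do not interact [CF].

To my knowledge, no invariant torus of (1.1) of dimension two or more has been desingularized before.

### New results

Let $\mathfrak t$ be the space of translations preserving $\mathcal U$, and let $\Gamma=\sum\Gamma_k$. Let $d$ be the number of degrees of freedom after reduction by translations, and put $q=d+\dim\mathfrak t$ and $r=2N-q$.

| case | $d$ | $q$ | $r$ |
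|---|---|---|---|
| bounded domain | $N$ | $N$ | $N$ |
| half-plane | $N-1$ | $N$ | $N$ |
| plane, $\Gamma=0$ | $N-2$ | $N$ | $N$ |
| plane, $\Gamma\ne0$ | $N-1$ | $N+1$ | $N-1$ |

We assume $d\ge1$. Write $\partial_\omega=\omega\cdot\partial_\varphi$ and $\mathbf e(\theta)=(\cos\theta,\sin\theta)$, and let $\langle\cdot\rangle$ be the mean over $\varphi\in\mathbb T^d$.

**Definition.** A *KAM torus* is a real-analytic embedding $Z$ of $\mathbb T^d$ into the collision-free configurations, together with $\omega\in\mathbb R^d$ and $V\in\mathfrak t$, such that:

1. $z_k(t)=Z_k(\varphi+\omega t)+tV$ solves (1.1) for every $\varphi$.
2. For some $\gamma,\tau_0>0$ we have $|\omega\cdot\ell|\ge\gamma|\ell|^{-\tau_0}$ for all $\ell\in\mathbb Z^d\setminus0$.
3. Let $X_i=\partial_{\varphi_i}Z$ for $i\le d$, and let $X_{d+1},\dots,X_q$ be a basis of the translations $(\mathsf t,\dots,\mathsf t)$, $\mathsf t\in\mathfrak t$. The $X_i$ are pointwise independent. Their constant linear combinations are the only analytic solutions $\xi:\mathbb T^d\to\mathbb R^{2N}$ of $\partial_\omega\xi=A(\varphi)\xi$, where $A$ is the linearization of (1.1) along $Z$.

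Condition 3 is Kolmogorov's twist condition (Lemma 3). In the plane with $\Gamma\ne0$, conservation of $\sum\Gamma_kz_k$ forces $V=0$.

**Theorem 1.** *Fix a KAM torus and $0<\kappa<1$. For all small $\varepsilon>0$ there is a compact set $\mathcal E_\varepsilon\subset[\kappa\varepsilon,\varepsilon]^N$ with*
$$\big|[\kappa\varepsilon,\varepsilon]^N\setminus\mathcal E_\varepsilon\big|\le C\varepsilon^{N+2}$$
*such that for every $(\varepsilon_1,\dots,\varepsilon_N)\in\mathcal E_\varepsilon$ there are real-analytic maps $w_k:\mathbb T^d\times\mathbb T\to\mathcal U$ with the following properties.*

*(a) The curve $w_k(\varphi,\cdot)$ bounds a domain $D_k(\varphi)$ of area $\pi\varepsilon_k^2$, and $\|w_k-Z_k-\varepsilon_k\mathbf e\|_{C^2}\le C\varepsilon^3$.*

*(b) For every $\varphi$, the vorticity*
$$\zeta(t)=\sum_k\frac{\Gamma_k}{\pi\varepsilon_k^2}\,\mathbf 1_{D_k(\varphi+\omega t)+tV}$$
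*solves the Euler equations for all $t\in\mathbb R$.*

*(c) The linearized contour dynamics on area-preserving normal displacements $h$ is reducible to constant coefficients, with purely imaginary spectrum. Its solutions satisfy $\|h(t)\|_{H^s}\le C_s(1+|t|)\|h(0)\|_{H^s}$.*

Thus the boundary of the $k$-th patch stays for all time within $C\varepsilon^3$ of the circle of radius $\varepsilon_k$ about the point vortex $z_k(t)$.

**Theorem 2.** *(a) In the plane, for all $N\ge2$ and all nonzero circulations with $\Gamma\ne0$, KAM tori fill a set of positive measure in $\mathbb R^{2N}$.*

*(b) For three planar vortices of the same sign, almost every configuration lies on a KAM torus.*

*(c) KAM tori also exist in the plane when $\Gamma=0$ and $N\ge3$, and in the half-plane when $\Gamma\neq0$ and $N\ge2$.*

Part (a) is Khanin's theorem together with the nondegeneracy that we need. For one vortex in a bounded domain, Theorem 1 covers every periodic orbit whose period has nonzero derivative in the energy. The additional spectral assumption of [HHR1] is not needed, and we exclude radii instead of energies.

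The radii can approximate any prescribed ratios, but we do not claim that they can be exactly equal. Nor do we claim nonlinear stability.

### Method

We take the main idea from [HHM]. The fast rotation of a small patch yields an accurate approximate solution without excluding parameters. The linearized equation then splits into the degenerate Fourier modes $\pm1$ and fast modes, coupled by a smoothing operator.

Two obstacles are new. With several frequencies, smoothing in space does not compensate the small divisors, so the whole linearized operator must be reduced. Also, the block on the modes $\pm1$ is singular, and we have no symmetry with which to remove its kernel.

We parametrize each boundary so that fluid particles move linearly in the parameter. The linearized operator then has constant coefficients up to an analytic kernel. Exact identities (Lemma 5) keep the singular block nilpotent and provide its solvability conditions.

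We also use the automatic reducibility of Lagrangian tori [LGJV], the KAM reduction step of [Ku, El], the symplectic form of [MW], and Kida's strained ellipse [Ki]. The treatment of the singular block is related to [BB].

## 2. The linearized point-vortex flow

Write $x=(x_1,x_2,x_3)\in\mathbb R^r\times\mathbb R^{q-r}\times\mathbb R^r$ and $Qx=x_1$.

**Lemma 3.** *The symplectic orthogonal of $\operatorname{span}(X_1,\dots,X_q)$ is $\operatorname{span}(X_1,\dots,X_r)$. There is an invertible analytic matrix $P(\varphi)$, whose first $q$ columns are the $X_i$, such that*
$$P^{-1}(\partial_\omega-A)P=\partial_\omega+B_0,\qquad B_0x=(Tx_3,0,0),$$
*where $T$ is a constant invertible matrix.*

*Proof.* Put $\mathcal L=\partial_\omega-A$. Since (1.1) is Hamiltonian,
$$\partial_\omega\Omega(\xi,\tilde\xi)=\Omega(\mathcal L\xi,\tilde\xi)+\Omega(\xi,\mathcal L\tilde\xi).$$
As $\mathcal LX_i=0$, each $\Omega(X_i,X_{i'})$ is constant. If one index is at most $d$, this constant is a sum of $\varphi$-derivatives, so it vanishes. For two translations it equals $\Gamma\,\mathsf t\wedge\tilde{\mathsf t}$. The first assertion follows by counting dimensions.

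For $i'\le r$, let $Y_{i'}$ be the solution of least norm of $\Omega(X_i,Y_{i'})=\delta_{ii'}$, $i\le q$. Then $(X,Y)$ is an analytic frame, and $\Omega(X_i,\mathcal LY_{i'})=0$. Hence $\mathcal LY=\mathsf X\,\tilde T(\varphi)$ for some matrix $\tilde T$, where $\mathsf X=(X_1,\dots,X_r)$. Set
$$T=\langle\tilde T\rangle,\qquad P=\big(X,\;Y-\mathsf X\,\partial_\omega^{-1}(\tilde T-T)\big).$$
This gives the conjugation. The kernel of $\partial_\omega+B_0$ consists of the constants with $Tx_3=0$. So the last requirement in condition 3 is equivalent to $\det T\neq0$. ∎

Since $\partial_\omega X_i=AX_i$, the matrix $\tilde T$ is a continuous function of $(Z,\partial_\varphi Z)$. Nondegeneracy is therefore a $C^1$-open condition among invariant tori.

## 3. The contour equation and its exact identities

Put $\nu_k=\Gamma_k/(2\pi\varepsilon_k^2)$, so the $k$-th patch has vorticity $2\nu_k$. Write
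$$w_k(\varphi,\theta)=Z_k(\varphi)+\varepsilon_kW_k(\varphi,\theta),$$
with $W_k$ close to $\mathbf e$. Let $\psi$ and $u$ be generated by $\sum2\nu_m\mathbf 1_{D_m(\varphi)}$. We solve
$$F_k(w,\alpha):=\mathcal D_kw_k+V-u(w_k)=0,\qquad \mathcal D_k=\partial_\omega+\alpha_k\partial_\theta,\tag{3.1}$$
for $w$ and $\alpha\in\mathbb R^N$. Equation (3.1) says that $w_k(\varphi+\omega t,\theta+\alpha_kt)+tV$ is a particle trajectory, so it implies Theorem 1(b).

A prime on a function denotes $\partial_\theta$, and $dF$ is the differential in $w$. Define
$$(Lh)_k=\mathcal D_kh_k+\sum_m\frac{\Gamma_m}{\pi\varepsilon_k\varepsilon_m}\,\partial_\theta\int_0^{2\pi}G\big(w_k(\theta),w_m(\vartheta)\big)h_m(\vartheta)\,d\vartheta .$$

**Lemma 4.** *For a variation $v$ of $w$, put $h_k=v_k\wedge W_k'$. Then*
$$dF_k[v]\wedge W_k'=(Lh)_k+\varepsilon_k^{-1}F_k'\wedge v_k.\tag{3.2}$$
*If $v_m=\tau_mW_m'$ for all $m$, with scalar functions $\tau_m$, then*
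$$dF_k[v]=(\mathcal D_k\tau_k)W_k'+\varepsilon_k^{-1}\tau_kF_k'.\tag{3.3}$$

*Proof.* Since $u\wedge b=-\nabla\psi\cdot b$,
$$F_k\wedge w_k'=(\partial_\omega w_k+V)\wedge w_k'+\partial_\theta[\psi(w_k)].\tag{3.4}$$
The variation of the first term on the right is $\varepsilon_k\partial_\omega h_k+\partial_\theta[(\partial_\omega w_k+V)\wedge v_k]$. The variation of $\psi(w_k)$ is
$$-u(w_k)\wedge v_k+\sum_m2\nu_m\varepsilon_m\int G(w_k,w_m)h_m\,d\vartheta .$$
Now use $\partial_\omega w_k+V-u(w_k)=F_k-\alpha_kw_k'$. This gives
$$dF_k[v]\wedge w_k'+F_k\wedge v_k'=\varepsilon_k(Lh)_k+(F_k\wedge v_k)',$$
which is (3.2). For (3.3), differentiate at $s=0$ along the reparametrizations $\theta\mapsto\theta+s\tau_k/\varepsilon_k$, which do not change $u$. ∎

On $N$-tuples of functions with zero $\theta$-mean, define
$$\Omega(h,\tilde h)=\sum_k\frac{\Gamma_k}\pi\int_0^{2\pi}(\partial_\theta^{-1}h_k)\,\tilde h_k\,d\theta .$$
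We call the span of the modes $e^{\pm\mathrm i\theta}$ the *centre space*, and identify it with $\mathbb R^{2N}$ through $h_k=\xi_k\cdot\mathbf e$. On it, $\Omega$ is the point-vortex form. The symmetry of $G$ gives
$$\partial_\omega\Omega(h,\tilde h)=\Omega(Lh,\tilde h)+\Omega(h,L\tilde h).\tag{3.5}$$

Let $v^i=\partial_{\varphi_i}w$ for $i\le d$, and $v^i=X_i$ for $d<i\le q$. Put
$$h^i_k=v^i_k\wedge W_k',\qquad E_k=F_k\wedge W_k'.$$

**Lemma 5.** *Suppose that $|D_k(\varphi)|=\pi\varepsilon_k^2$ for all $k$ and $\varphi$. Then $h^i$ and $E$ have zero $\theta$-mean, and*
$$\langle\Omega(h^i,h^{i'})\rangle=0\quad(i\le q,\ i'\le r),\qquad\langle\Omega(h^i,E)\rangle=0\quad(i\le q).\tag{3.6}$$
*This holds whether or not $w$ solves (3.1).*

*Proof.* The integral $\varepsilon_k\int h_k^i\,d\theta$ is the variation of area along $v^i$, so it vanishes. By (3.4), $E$ also has zero mean.

Let $i\neq i'$ be at most $d$, and fix $k$. On the three-torus with coordinates $(\varphi_i,\varphi_{i'},\theta)$, let $\lambda$ be the pullback under $w_k$ of a primitive of the area form. Then $\lambda\wedge d\lambda=0$, because it is a three-form pulled back from the plane.

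The area is constant. So we can subtract an exact form from $\lambda$ to obtain a form $\tilde\lambda$ whose $d\theta$-coefficient is constant. Then $\partial_\theta\tilde\lambda_i=-\varepsilon_kh_k^i$, and likewise for $i'$. By Stokes' theorem,
$$0=\int\tilde\lambda\wedge d\tilde\lambda=\varepsilon_k\int\big(\tilde\lambda_ih_k^{i'}-\tilde\lambda_{i'}h_k^i\big)=-2\varepsilon_k^2\int(\partial_\theta^{-1}h_k^i)\,h_k^{i'}.$$

If $v^i$ is a translation $\mathsf t$, then $\varepsilon_kh_k^i=(\mathsf t\wedge w_k)'$. Hence $\Omega(h^i,h^{i'})$ is the variation along $v^{i'}$ of $\sum2\nu_k\int_{D_k}\mathsf t\wedge x\,dx$. For $i'\le d$ this is a $\varphi$-derivative. For a translation $\tilde{\mathsf t}$ it equals $\Gamma\,\mathsf t\wedge\tilde{\mathsf t}$, which vanishes in the cases where $r>d$. This proves the first identity.

The first term on the right of (3.4) contributes to $E$ a constant combination of $h^1,\dots,h^r$. The second term contributes
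$$\sum_k2\nu_k\varepsilon_k\int\psi(w_k)h_k^i\,d\theta$$
to $\Omega(E,h^i)$. This is the variation along $v^i$ of the energy $\frac12\iint G\zeta\zeta$. It is a $\varphi$-derivative for $i\le d$ and zero for translations. ∎

## 4. Analytic bounds and the first approximation

Our parameter is $\nu$. It ranges over the box $\mathcal C_0$ corresponding to $\varepsilon_k\in[\kappa\varepsilon,\varepsilon]$, and over the complex $1$-neighbourhood of that box. Constants $C$ are independent of $\varepsilon$ and $\nu$.

Planar vectors are complexified componentwise. When we identify $\mathbb R^2$ with $\mathbb C$, expressions such as $\overline W$, $|W|^2$ and $\operatorname{Re}W$ mean their holomorphic extensions from real $(\varphi,\theta,\nu)$. The identities of Section 3 extend by analytic continuation.

For a function with Fourier coefficients $f_{\ell j}$, put
$$\|f\|_\sigma=\sum|f_{\ell j}|e^{\sigma(|\ell|+|j|)},\qquad\|f\|_{\sigma,2}=\|f\|_\sigma+\|f'\|_\sigma+\|f''\|_\sigma .$$
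We use the same algebra norm for kernels in $(\varphi,\theta,\vartheta)$. For $a=(k,j)$ with $j\ne0$, let $\mathsf b_a$ be the mode $e^{\mathrm ij\theta}$ on the $k$-th contour. We call $a$ *normal* if $|j|\ge2$. For $\varphi$-dependent operators on functions of zero mean, put
$$\|R\|_\sigma=\sum_{\ell,a,a'}|R_{aa'}(\ell)|e^{\sigma(|\ell|+|j|+|j'|)}.$$
This norm is submultiplicative and invariant under transposition, and $\|Rh\|_\sigma\le\|R\|_\sigma\|h\|_\sigma$.

Fix $\sigma_0\le1$ so that $P^{\pm1}$ and $G_{km}(Z_k+x,Z_m+y)$ are bounded and holomorphic for $|\operatorname{Im}\varphi|<3\sigma_0$ and small complex $x,y$.

### Bounds

Define
$$\Theta[W]=\log\frac{|W(\theta)-W(\vartheta)|}{|\mathbf e(\theta)-\mathbf e(\vartheta)|},\qquad U[W]=-\frac1{2\pi}\int\big(\log|\mathbf e(\theta)-\mathbf e(\vartheta)|+\Theta[W]\big)W'(\vartheta)\,d\vartheta .$$
Convolution with $-\frac1{2\pi}\log|\mathbf e(\theta)-\mathbf e(\vartheta)|$ multiplies $e^{\mathrm ij\theta}$ by $1/(2|j|)$.

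By Green's formula, the logarithmic part of the self-induced velocity is $2\nu_k\varepsilon_kU[W_k]$. The remaining velocity at $w_k$ is
$$\sum_m\frac{\Gamma_m}\pi\int_0^{2\pi}\!\!\int_0^1J\nabla_xG_{km}\big(w_k,Z_m+s\varepsilon_mW_m(\vartheta)\big)\,(W_m\wedge W_m')(\vartheta)\,s\,ds\,d\vartheta .$$
We write it as
$$\sum_m\frac{|D_m|}{\pi\varepsilon_m^2}\Gamma_mJ\nabla_xG_{km}(Z_k,Z_m)+\varepsilon I_k[W].$$
On functions of zero mean,
$$L=\partial_\omega+\operatorname{diag}\ \mathrm i(j\alpha_k-\nu_k\operatorname{sgn}j)+K,$$
where $K$ has kernel
$$K_{km}=\delta_{km}\frac{\nu_k}\pi\partial_\theta\Theta[W_k]+\frac{\Gamma_m}{\pi\varepsilon_k\varepsilon_m}\partial_\theta\big[G_{km}(w_k(\theta),w_m(\vartheta))-G_{km}(w_k(\theta),Z_m)\big].\tag{4.1}$$

The quotient $(e^{\mathrm ij\theta}-e^{\mathrm ij\vartheta})/(e^{\mathrm i\theta}-e^{\mathrm i\vartheta})$ is a sum of $|j|$ monomials of total degree at most $|j|+1$. Thus $\Theta[W]=\operatorname{Re}\log(1+\mathsf q)$, where $\mathsf q$ is linear in $W-\mathbf e$ and $\|\mathsf q\|_\sigma+\|\partial_\theta\mathsf q\|_\sigma\le C\|W-\mathbf e\|_{\sigma,2}$.

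Expand the logarithm and $G_{km}$ in power series. This shows that $U$, $I_k$ and $\varepsilon^2K$ are holomorphic on a fixed small ball $\|W-\mathbf e\|_{\sigma,2}<2c$, with bounded $\|\cdot\|_\sigma$-norms, uniformly in $\varepsilon$ and $\sigma\le\sigma_0$.

A variation $v$ of $w$ changes $W_k$ by $v_k/\varepsilon_k$. For $\|W-\mathbf e\|_{\sigma,2}\le c$ and $|\alpha-\nu|\le1$, Cauchy's estimates therefore give
$$\begin{gathered}\|dF[v]-\partial_\omega v\|_\sigma\le C\varepsilon^{-2}\|v\|_{\sigma,2},\\ \|d^2F[v,v]\|_\sigma\le C\varepsilon^{-3}\|v\|_{\sigma,2}^2,\qquad\|dK[v]\|_\sigma\le C\varepsilon^{-3}\|v\|_{\sigma,2}.\end{gathered}\tag{4.2}$$
If moreover $\|W-\mathbf e\|_{\sigma,2}\le C\varepsilon^2$ and $v$ preserves all areas to first order, then
$$\big\|dF_k[v]-\partial_\omega v_k-\nu_k(\partial_\theta-2\,dU[\mathbf e])v_k\big\|_\sigma\le C\|v\|_{\sigma,2}.\tag{4.3}$$

### The first approximation

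Let $\mathbf P$ act as $P$ on the centre space and as the identity on normal modes.

**Lemma 6.** *There are $w,\alpha$, holomorphic in $\nu$ and real for real $\nu$, with $|D_k|=\pi\varepsilon_k^2$ and*
$$\|W-\mathbf e\|_{\sigma_0,2}+|\alpha-\nu|\le C\varepsilon^2,\qquad\|F\|_{\sigma_0}\le C\varepsilon^4,$$
$$\mathbf P^{-1}L\mathbf P=\partial_\omega+\Big(B_0\oplus\operatorname*{diag}_{|j|\ge2}\mathrm i(j\alpha_k-\nu_k\operatorname{sgn}j)\Big)+R,\qquad\|R\|_{\sigma_0}\le C\varepsilon .$$

*Proof.* Fix $k$. By harmonicity,
$$\mathsf u_k(x):=\sum_m\Gamma_mJ\nabla_xG_{km}(Z_k+x,Z_m)=\partial_\omega Z_k+V+\sum_{n\ge1}s_n(\varphi)\bar x^n .$$
Set
$$\alpha_k=\nu_k-\frac{2\langle|s_1|^2\rangle}{\nu_k},\qquad\chi=-\frac2{\nu_k}\partial_\omega^{-1}\big(|s_1|^2-\langle|s_1|^2\rangle\big),\qquad W_k=b_0e^{\mathrm i\theta}+\sum_{n=1}^3b_ne^{-\mathrm in\theta},$$
where
$$b_1=\frac{\mathrm is_1e^{-\mathrm i\chi}}{\nu_k}+\frac{\partial_\omega s_1}{\nu_k^2},\qquad b_n=\frac{\mathrm i\varepsilon_k^{n-1}s_n}{n\nu_k}\quad(n=2,3),\qquad b_0=e^{\mathrm i\chi}\Big(1+\sum_{n=1}^3n|b_n|^2\Big)^{1/2}.$$
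The curve $W_k$ encloses area $\pi$. Also $\chi=O(\varepsilon^2)$ and $b_n=O(\varepsilon^{n+1})$ for $n\ge1$. All $O$-terms in this proof are in the norms above.

*The error.* For $f$ harmonic near $Z_m$, the mean of $f$ over $D_m$ is $f(Z_m)+O(\varepsilon^4)$. Indeed, the linear Taylor term contributes $O(\varepsilon\cdot\varepsilon^3)$, since $W_m$ is $O(\varepsilon^3)$-close to a centred ellipse. The higher terms are $O(\varepsilon^2)$ and have zero mean on the disc, while $W_m-\mathbf e=O(\varepsilon^2)$. Hence
$$u(w_k)=2\nu_k\varepsilon_kU[W_k]+\mathsf u_k(\varepsilon_kW_k)+O(\varepsilon^4).$$
Expanding the logarithm in the definition of $U$ gives
$$U[b_0e^{\mathrm i\theta}+b_1e^{-\mathrm i\theta}]=\frac{\mathrm i(|b_0|^2-|b_1|^2)}{2\bar b_0}e^{\mathrm i\theta},\qquad dU[\mathbf e](be^{-\mathrm in\theta})=0\quad(n\ge1).$$
In the second identity, the singular kernel contributes $-\frac{\mathrm i}2be^{-\mathrm in\theta}$, and the variation of $\Theta$ contributes its negative. Thus $2\nu_kU[W_k]=\mathrm i\nu_ke^{\mathrm i\theta}/\bar b_0+O(\varepsilon^3)$, and
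$$\begin{aligned}\frac{F_k}{\varepsilon_k}={}&\Big(\partial_\omega b_0+\mathrm i\alpha_kb_0-\frac{\mathrm i\nu_k}{\bar b_0}-s_1\bar b_1\Big)e^{\mathrm i\theta}+\big(\partial_\omega b_1-\mathrm i\alpha_kb_1-s_1\bar b_0\big)e^{-\mathrm i\theta}\\&-\sum_{n=2}^3\big(\mathrm in\alpha_kb_n+\varepsilon_k^{n-1}s_n\big)e^{-\mathrm in\theta}+O(\varepsilon^3).\end{aligned}$$
The first bracket equals $\mathrm i(\partial_\omega\chi+\alpha_k-\nu_k+2|s_1|^2/\nu_k)+O(\varepsilon^4)=O(\varepsilon^4)$. The others are $O(\varepsilon^4)$ by the choice of the $b_n$.

*The linearized operator.* We have $\Theta[W_k]=-\operatorname{Re}(b_1e^{-\mathrm i(\theta+\vartheta)})+O(\varepsilon^3)$. So (4.1) gives
$$K_{km}=-\frac{\delta_{km}}\pi\operatorname{Re}\big(s_1e^{-\mathrm i(\theta+\vartheta)}\big)+\frac{\Gamma_m}\pi J\mathbf e(\theta)\cdot\nabla_x\nabla_yG_{km}(Z_k,Z_m)\,\mathbf e(\vartheta)+O(\varepsilon).$$
The main term annihilates normal modes. It sends $h_m=\xi_m\cdot\mathbf e$ to
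$$-\mathbf e\cdot\Big(s_1\bar\xi_k+\sum_m\Gamma_mJ\nabla_x\nabla_yG_{km}(Z_k,Z_m)\xi_m\Big)=-\mathbf e\cdot(A\xi)_k .$$
On the centre space, the diagonal part of $L$ is $(\alpha_k-\nu_k)\partial_\theta=O(\varepsilon^2)$. Lemma 3 finishes the proof. ∎

## 5. The iteration

Set
$$\eta_n=\varepsilon^{\frac12(3/2)^n},\qquad\rho_n=\eta_n^{1/4},\qquad\sigma_n=\tfrac12\sigma_0(1+2^{-n}),$$
$$\delta_n=(\sigma_n-\sigma_{n+1})/k_0,\qquad M_n=\lceil10\,\delta_n^{-1}\log(1/\eta_n)\rceil .$$
Here $k_0$ is a fixed bound for the number of Cauchy and Fourier-tail estimates in one step. Each such estimate shrinks the strip by $\delta_n$. We have $M_n\le C3^n\log(1/\varepsilon)$. Hence, for all fixed $C,c>0$,
$$\sup_nM_n^C\eta_n^c\to0\quad(\varepsilon\to0),\qquad e^{-\delta_nM_n}\le\varepsilon^4\eta_n^2.\tag{5.1}$$

At stage $n$ we have a compact set $\mathcal C_n\subset\mathcal C_0$ and its complex $\rho_n$-neighbourhood $\mathcal O_n$. We also have $w,\alpha,R$ and
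$$\Phi=\mathbf P(I+\Psi),\qquad\Lambda=B\oplus\operatorname*{diag}_{a\text{ normal}}(\mathrm i\mu_a),\qquad\mu_{k,j}=j\alpha_k-\nu_k\operatorname{sgn}j+\tilde\mu_{k,j}.$$
The operator $\Lambda$ is independent of $\varphi$, and $B$ acts on the centre space. All objects are holomorphic on $\mathcal O_n$. For real $\nu$, $w$ and $\alpha$ are real and the operators preserve real functions.

The inductive hypotheses, uniformly on $\mathcal O_n$, are as follows.

**(H1)** $|D_k|=\pi\varepsilon_k^2$ and $\|F(w,\alpha)\|_{\sigma_n}\le\varepsilon^3\eta_n$.

**(H2)** $L\Phi=\Phi(\partial_\omega+\Lambda+R)$, with $\|R\|_{\sigma_n}\le\eta_n$ and $|B^2|\le\eta_n^{1/2}$.

**(H3)** If $n\ge1$, the increments from stage $n-1$ satisfy
$$\varepsilon^{-3}\|\Delta w\|_{\sigma_n,2}+|\Delta\alpha|+\|\Delta\Psi\|_{\sigma_n}+|\Delta B|+\sup_a|\Delta\tilde\mu_a|\le\eta_n^{1/2}.$$

Lemma 6 gives stage $0$, with $\Psi=0$, $B=B_0$ and $\tilde\mu=0$. Assume the hypotheses through stage $n$. Summing (H3) shows that $\|W-\mathbf e\|_{\sigma_n,2}\le C\varepsilon^2$. It also shows that $\alpha-\nu$, $\Psi$, $B-B_0$ and $\tilde\mu$ are $o(1)$ as $\varepsilon\to0$, uniformly in $n$.

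We now drop the index $n$. We write $f\prec b$ if $\|f\|_\sigma\le CM^Cb$ on $\mathcal O_{n+1}$, where $\sigma\in[\sigma_{n+1},\sigma_n]$ is the current strip and $C$ is independent of $n$ and $\varepsilon$. Differentiation in the angles preserves $\prec$. Let $\Pi$ be the truncation to $|\ell|,|j|,|j'|\le M$. A subscript $c$ denotes the centre component.

### Step 0: divisors

Let $\mathcal C_{n+1}$ be the set of $\nu\in\mathcal C_n$ at which all the numbers
$$\omega\cdot\ell+j\alpha_k\quad(j\ne0),\qquad\omega\cdot\ell+\mu_a,\qquad\omega\cdot\ell+\mu_a-\mu_{a'}\quad(a\ne a')\tag{5.2}$$
have modulus at least $2M^{-d-3}$. Here $a,a'$ are normal, and all Fourier indices have size at most $M$.

By Cauchy's estimate, these numbers vary by at most $CM\rho_{n+1}/\rho_n=CM\eta^{1/8}$ within distance $\rho_{n+1}$ of such a point. So they have modulus at least $M^{-d-3}$ on $\mathcal O_{n+1}$.

For the first family this implies
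$$|\omega\cdot\ell+j\alpha_k|^{-1}\prec\varepsilon^2.\tag{5.3}$$
Indeed, if $|\omega\cdot\ell|\le|\alpha_k|/2$, the divisor is at least $|\alpha_k|/2$. Otherwise $M\ge c\varepsilon^{-2}$.

Let $\mathcal N$ be left or right multiplication by $\pm B$, or the commutator with $B$. By (H2), $|\mathcal N^3|\le C\eta^{1/2}$. The identity
$$(z+\mathcal N)(z^2-z\mathcal N+\mathcal N^2)=z^3+\mathcal N^3$$
and (5.1) give $(z+\mathcal N)^{-1}\prec1$ whenever $z^{-1}\prec1$. Together with (5.2) and the Diophantine condition, this has two consequences.

* **(D1)** On truncated functions, $\partial_\omega+\Lambda$ has an inverse $\prec1$ off the block of $\varphi$-independent centre vectors. The same holds for $g\mapsto\partial_\omega g-g\Lambda$ on linear forms.
* **(D2)** On truncated operators, $S\mapsto\partial_\omega S+[\Lambda,S]$ has an inverse $\prec1$ off the $\varphi$-independent centre–centre block and the $\varphi$-independent normal diagonal.

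### Step 1: the centre block

Put $f^i=\Phi^{-1}h^i$ and $g^i=\Omega(h^i,\Phi\,\cdot)$. We norm the linear form $g^i$ like a function, through its coefficients $g^i(\mathsf b_a)$. Then $f^i,g^i\prec1$.

By the symmetries of (3.1), $dF[v^i]$ is $\partial_{\varphi_i}F$ or $0$. So (3.2) and (H1) give $Lh^i\prec\eta$. By (H2) and (3.5),
$$(\partial_\omega+\Lambda)f^i\prec\eta,\qquad\partial_\omega g^i-g^i\Lambda\prec\eta .\tag{5.4}$$
Apply (D1) to the truncations and (5.1) to the tails. This gives
$$f^i-\langle f_c^i\rangle\prec\eta,\qquad g^i-\langle g_c^i\rangle\prec\eta.\tag{5.5}$$
Let $\mathbf f$ be the matrix with columns $\langle f^i_c\rangle$, $i\le r$. Let $\mathbf g$ be the matrix with rows $\langle g_c^i\rangle$, $i\le q$. Averaging (5.4), and combining (5.5) with the first identity in (3.6), we find
$$B\mathbf f\prec\eta,\qquad\mathbf gB\prec\eta,\qquad\mathbf g\mathbf f\prec\eta.\tag{5.6}$$

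For real angles, $h^i=X_i+o(1)$ and $\Phi=\mathbf P+o(1)$, uniformly in $n$. Hence $Q\mathbf f=I+o(1)$. Also, $\mathbf g$ is $o(1)$-close to the constant matrix with rows $\Omega(X_i,P\,\cdot)$. By Lemma 3, the kernel of that matrix is $\{x_2=x_3=0\}$. Therefore
$$|x|\le C(|Qx|+|\mathbf gx|)\qquad(x\in\mathbb C^{2N}).\tag{5.7}$$

The matrix $B-\mathbf f(Q\mathbf f)^{-1}QB$ is annihilated by $Q$, and its product with $\mathbf g$ is $\prec\eta$. By (5.7) it is itself $\prec\eta$. Multiplying on the left by $B$ and using (5.6), we improve (H2) to
$$B^2\prec\eta.\tag{5.8}$$

### Step 2: the normal correction

Let $y=\Phi^{-1}E\prec\varepsilon^3\eta$. The second identity in (3.6) says that $\langle g^i(y)\rangle=0$. By (5.5), $\mathbf g\langle y_c\rangle\prec\varepsilon^3\eta^2$.

Since $T$ is invertible and $B=B_0+o(1)$, there is a unique $x=(0,0,x_3)$ with $Q(Bx+\langle y_c\rangle)=0$. It satisfies $x\prec\varepsilon^3\eta$. By (5.6) and (5.7),
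$$Bx+\langle y_c\rangle\prec\varepsilon^3\eta^2 .$$
Using (D1), define
$$h=\Phi\big(x-(\partial_\omega+\Lambda)^{-1}\Pi(y-\langle y_c\rangle)\big).$$
Then $h$ has zero $\theta$-mean, $h\prec\varepsilon^3\eta$, and
$$Lh+E=\Phi\big(Bx+\langle y_c\rangle+(I-\Pi)y+R\Phi^{-1}h\big)\prec\varepsilon^3\eta^2.\tag{5.9}$$

### Step 3: the tangential correction

Put $\mathbf n_k=-JW_k'/|W_k'|^2$, so that $\mathbf n_k\wedge W_k'=1$. Let $\tilde F=F+dF[(h_m\mathbf n_m)_m]$, and decompose
$$\tilde F_k=(\tilde F_k\wedge W_k')\,\mathbf n_k+p_kW_k',\qquad p_k=\frac{\tilde F_k\cdot W_k'}{|W_k'|^2}.$$
By (3.2) and (5.9), $\tilde F_k\wedge W_k'\prec\varepsilon^3\eta^2$. By (4.3) and $W-\mathbf e=O(\varepsilon^2)$,
$$p_k-\nu_k\mathcal Mh_k\prec\varepsilon^3\eta,\qquad\mathcal Mh:=J\mathbf e\cdot(\partial_\theta-2\,dU[\mathbf e])(h\mathbf e).$$

The functional $U$ commutes with rotations of the plane and with shifts of $\theta$. So $\mathcal M$ commutes with shifts of $\theta$, and it preserves zero mean. Thus $p_k\prec\varepsilon\eta$, while the $\theta$-mean of $p_k$ is $\prec\varepsilon^3\eta$.

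Solve
$$\mathcal D_k\tau_k+\varepsilon_k\beta_k=-\Pi p_k$$
for a constant $\beta_k$ and a trigonometric polynomial $\tau_k$ with zero mean on $\mathbb T^{d+1}$. Use (5.3) for $j\ne0$ and the Diophantine condition for $j=0$. This gives
$$\tau_k\prec\varepsilon^3\eta,\qquad\beta_k\prec\varepsilon^2\eta .$$

Set $v_k=h_k\mathbf n_k+\tau_kW_k'$ and $\alpha_+=\alpha+\beta$. By (3.3) and (5.1),
$$F_k+dF_k[v]+\beta_kw_k'\prec\varepsilon^3\eta^2.$$
By (4.2), the Taylor remainder, including the term $\beta_kv_k'$, is $\prec\varepsilon^{-3}(\varepsilon^3\eta)^2$. Hence $F(w+v,\alpha_+)\prec\varepsilon^3\eta^2$.

Since $h_k$ has zero mean, the curve $W_k+v_k/\varepsilon_k$ encloses an area $\mathcal A_k(\varphi)$ with $\mathcal A_k-\pi\prec\varepsilon^4\eta^2$. Put
$$W_{k,+}=(\pi/\mathcal A_k)^{1/2}(W_k+v_k/\varepsilon_k).$$
This restores the area exactly. It changes $w+v$ by $\prec\varepsilon^5\eta^2$, and so, by (4.2), it changes $F$ by $\prec\varepsilon^3\eta^2$. Therefore
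$$w_+-w\prec\varepsilon^3\eta,\qquad F(w_+,\alpha_+)\prec\varepsilon^3\eta^2.\tag{5.10}$$

### Step 4: reduction of the new linearized operator

By (4.2) and (5.10), $K_+-K\prec\eta$. Write $(\beta_k\partial_\theta)_k=\Xi_c+\Xi$, where $\Xi_c$ acts on the centre space and $\Xi$ on normal modes. Since $\Xi$ commutes with $\mathbf P$,
$$\Phi^{-1}L_+\Phi=\partial_\omega+\Lambda+\Xi+\tilde R,$$
$$\tilde R=R+\Phi^{-1}(K_+-K+\Xi_c)\Phi+(I+\Psi)^{-1}[\Xi,\Psi]\prec\eta .$$
Let $\tilde R_0$ consist of the centre–centre block and the normal diagonal of $\langle\Pi\tilde R\rangle$. By (D2) there is $S\prec\eta$ with
$$\partial_\omega S+[\Lambda,S]=\tilde R_0-\Pi\tilde R .$$
Put $\Phi_+=\Phi(I+S)$ and $\Lambda_+=\Lambda+\Xi+\tilde R_0$. The term $\Xi$ replaces $\alpha$ by $\alpha_+$ in $\mu_a$, and $\tilde R_0$ updates $B$ and $\tilde\mu$. The conjugation in (H2) holds with
$$R_+=(I+S)^{-1}\big((I-\Pi)\tilde R+[\Xi,S]+\tilde RS-S\tilde R_0\big)\prec\eta^2 .$$
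By (5.8), $B_+^2\prec\eta$. The sum of the increments in (H3) is also $\prec\eta$.

For small $\varepsilon$, independently of $n$, (5.1) gives
$$CM^C\eta^2\le\eta_{n+1},\qquad CM^C\eta\le\eta_{n+1}^{1/2}.$$
Every operation above preserves holomorphy and reality. So (H1)–(H3) hold at stage $n+1$.

## 6. Proof of Theorem 1

**Convergence.** Let $\mathcal C_\infty=\bigcap\mathcal C_n$, and let $\mathcal E_\varepsilon$ be the corresponding set of radii. By (H3), for $\nu\in\mathcal C_\infty$ the construction converges on the strip $\sigma_0/2$. The limit has the prescribed areas and satisfies
$$F=0,\qquad\|W-\mathbf e\|_{\sigma_0/2}\le C\varepsilon^2,\qquad L\Phi=\Phi(\partial_\omega+\Lambda),\qquad B^2=0 .$$
This proves (a) and (b).

**Measure.** A holomorphic function bounded by $\eta_n^{1/2}$ on $\mathcal O_n$ has Lipschitz constant at most $C\eta_n^{1/2}/\rho_n=C\eta_n^{1/4}$ on $\mathcal C_n$. This follows from Cauchy's estimate for points closer than $\rho_n/2$, and from the supremum bound otherwise. By Lemma 6 and (H3), the functions $\alpha-\nu$ and $\tilde\mu_a$ at stage $n$ therefore have Lipschitz constant $o(1)$ on $\mathcal C_n$, uniformly in $n$ and $a$.

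Put $\hat\jmath=j-\operatorname{sgn}j$. For $|j|,|j'|\ge2$ we have $|j|\le2|\hat\jmath|$ and $|j-j'|\le2|\hat\jmath-\hat\jmath'|$. So each divisor in (5.2) has the form
$$\omega\cdot\ell+\mathbf m\cdot\nu+f(\nu),\qquad\mathbf m\in\mathbb Z^N\setminus0,\qquad\operatorname{Lip}f\le o(1)|\mathbf m| .$$
Choose $k$ with $|\mathbf m_k|$ maximal. On each line parallel to the $\nu_k$-axis, the points of $\mathcal C_n$ excluded by this divisor form a set of diameter at most $CM_n^{-d-3}$.

There are at most $CM_n^{d+2}$ divisors at stage $n$, and $\mathcal C_0$ has sides $O(\varepsilon^{-2})$. By Fubini's theorem,
$$|\mathcal C_0\setminus\mathcal C_\infty|\le C\varepsilon^{-2(N-1)}\sum_nM_n^{-1}\le C\varepsilon^{2-2N}.$$
The map from $\nu$ to the radii has Jacobian $O(\varepsilon^{3N})$. This gives the bound $C\varepsilon^{N+2}$.

**Linear stability.** By (3.2), the linearized evolution is $Lh=0$ with $\partial_\omega$ replaced by $\partial_t$. The map $\Phi$ conjugates it to $\partial_t+\Lambda$.

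For normal $a$, put $h=\Phi\mathsf b_a$, so that $Lh=\mathrm i\mu_ah$. Averaging (3.5) gives
$$(\mu_a-\bar\mu_a)\langle\Omega(h,\bar h)\rangle=0 .$$
We have $\Omega(\mathsf b_a,\bar{\mathsf b}_a)=2\Gamma_k/(\mathrm ij)$ and $\|h-\mathsf b_a\|_0\le o(1)e^{-\sigma_0|j|/2}$. So the average is nonzero, and $\mu_a$ is real.

Finally, $e^{-tB}=I-tB$, and $\Phi^{\pm1}(\varphi)$ are uniformly bounded on $H^s$. This proves (c). ∎

## 7. Proof of Theorem 2

We use two classical theorems on real-analytic Hamiltonians on open subsets of $\mathbb R^{2d}$. Here a KAM torus is defined as in Section 1, with no translations.

* **(K1)** If an analytic family $H_\lambda$ has a KAM torus at $\lambda=0$, then for small $\lambda$ it has one with the same frequency, depending analytically on $\lambda$ [Ko, Mo].
* **(K2)** Every $C^1$-neighbourhood of a KAM torus contains analytic invariant Diophantine tori that fill a set of positive measure. This is the KAM theorem [Pö] applied to the Birkhoff normal form at the torus.

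By the remark after Lemma 3, sufficiently close tori in (K2) are again KAM tori.

**Coordinates.** Order the vortices so that $S_n=\Gamma_1+\dots+\Gamma_n\ne0$ for $n<N$. For example, if $\Gamma\ge0$, list the positive circulations first. Let $c_n$ be the centre of vorticity of the first $n$ vortices, and put $x_n=z_{n+1}-c_n\in\mathbb C$.

If $\Gamma\ne0$, then $\Omega$ is diagonal in $(x_1,\dots,x_{N-1},c_N)$, with weights $m_n=S_n\Gamma_{n+1}/S_{n+1}$ and $\Gamma$. Write $\mathsf x=(x_1,\dots,x_{N-2})$ and $x=x_{N-1}$. The planar Hamiltonian is
$$H_N=H_{N-1}(\mathsf x)+b\log|x|+f(\mathsf x,1/x),\qquad b=\frac{\Gamma_NS_{N-1}}{2\pi}\neq0,\tag{7.1}$$
where
$$f=\frac{\Gamma_N}{2\pi}\sum_{k<N}\Gamma_k\log\Big|1-\frac{z_k-c_{N-1}}x\Big|.$$
The function $f$ is real-analytic near $1/x=0$. It is $O(|x|^{-2})$, because the linear term cancels.

### Proof of (a)

The variable $c_N$ is constant and decouples. By (K2), it suffices to find one KAM torus in the variables $x_n$. We use induction on $N$. For $N=2$, the orbits are circles with frequency proportional to $|x|^{-2}$, and each is a KAM torus.

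For the inductive step, put
$$x=|x|e^{\mathrm i\vartheta},\qquad\mathsf x=e^{\mathrm i\vartheta}\mathsf y,\qquad I=\tfrac12\sum_nm_n|x_n|^2 .$$
The coordinates $(\mathsf y,\vartheta,I)$ are canonical, and $\vartheta$ is cyclic. Write $m=m_{N-1}$ and $I=m/(2\lambda^2)$. Then (7.1) becomes
$$H_N=-b\log\lambda+H_{N-1}(\mathsf y)+\lambda^2\tilde f(\mathsf y,\lambda),$$
with $\tilde f$ analytic near $\lambda=0$.

By induction and (K1), the $\mathsf y$-system has an analytic family of KAM tori $\mathsf y(\varphi;\lambda)$ with fixed frequency $\omega$. Along them, $\dot\vartheta=\partial_IH_N$ has mean
$$\varpi=b\lambda^2/m+O(\lambda^4).$$
So $d\varpi/dI\ne0$ for small $\lambda>0$, and $(\omega,\varpi)$ is Diophantine for almost all such $\lambda$. Solve $\partial_\omega\chi=\partial_IH_N-\varpi$ with $\langle\chi\rangle=0$. We obtain the embedded invariant torus
$$(\varphi,\phi)\mapsto\big(\mathsf y(\varphi;\lambda),\ \phi+\chi(\varphi;\lambda),\ I\big).$$

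It remains to check nondegeneracy. Let $\mathcal L$ be the linearized operator on this torus, and let $Y$ be the derivative of the family in $I$. Differentiating the invariance equation gives $\mathcal LY=-(d\varpi/dI)\,\partial_\vartheta$.

Suppose $\mathcal L\xi=0$. The $I$-component of $\xi$ is a constant $\xi_I$. The $\mathsf y$-component of $\xi-\xi_IY$ solves the linearized $\mathsf y$-system. By Lemma 3 and the nonresonance of $(\omega,\varpi)$, it is a constant combination of the $\partial_{\varphi_i}\mathsf y$.

After subtracting the corresponding tangent vectors, only a $\vartheta$-component $\xi_\vartheta$ remains. It satisfies
$$(\partial_\omega+\varpi\partial_\phi)\xi_\vartheta=(d\varpi/dI)\,\xi_I .$$
Averaging gives $\xi_I=0$, and then $\xi_\vartheta$ is constant. So the torus is nondegenerate.

### Proof of (c)

If $\Gamma=0$, then $x$ is conserved, $\dot c_{N-1}=J\nabla_xH_N/\Gamma_N$, and $\mathsf x$ evolves under (7.1) with $x$ as a parameter. Part (a) and (K1) give tori for large $|x|$. Their mean drift is
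$$V(x)=\frac{b\,Jx}{\Gamma_N|x|^2}+O(|x|^{-3}).$$
The error has derivative $O(|x|^{-4})$, so $dV/dx$ is invertible. The nondegeneracy argument above applies with $(\vartheta,I,\varpi)$ replaced by $(c_{N-1},x,V)$, and with no new angle.

In the half-plane with $\Gamma\ne0$, the height $y$ of $c_N$ is conserved, and
$$H=H_N-\frac{\Gamma^2}{4\pi}\log(2y)+O(y^{-2}),$$
with a remainder analytic in $1/y$. The mean drift is $\Gamma/(4\pi y)+O(y^{-3})$, and the same argument applies.

### Proof of (b)

By time reversal we may assume $\Gamma_k>0$. In the variables $(x_1,x_2)$, the functions $H$ and $I$ commute. The quotient of $\{I=1\}$ by rotations is a sphere. On it, $H$ is analytic and bounded above, except that it tends to $-\infty$ at the three binary collisions.

Almost every point of the sphere lies on a nonconstant periodic orbit of the reduced flow. Each component of the union of these orbits is an open annulus. Its orbits are labelled by their energy $\mathsf h\in(\mathsf h_-,\mathsf h_+)$, and their period $\mathcal T(\mathsf h)$ is analytic.

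*The period is unbounded on each annulus.* Suppose it is bounded. If $\mathsf h_-=-\infty$, the orbits at that end shrink to a collision. At an end with finite energy, a limit point of the orbits is periodic or stationary. It must be stationary, by maximality of the annulus. Bounded periods and Gronwall's inequality then give orbits of arbitrarily small diameter near that end.

Choose such a small orbit near each end, on either side of a fixed orbit. The complement of the region between them consists of two small discs. These cannot contain all three collision points, a contradiction.

*The twist does not vanish identically.* Take analytic action-angle coordinates near a regular torus, with actions $\mathbf I$ and frequency map $\omega(\mathbf I)\ne0$. Suppose that $\det d\omega\equiv0$.

The dilation $z\mapsto s^{1/2}z$ divides $\omega$ by $s$ and adds $\mathsf c\log s$ to $H$, where $\mathsf c=\frac1{4\pi}\sum_{k<m}\Gamma_k\Gamma_m>0$. So $\omega$ lies in the range of $d\omega$, and therefore spans it. Hence $\omega$ has a constant direction $\mathbf a$.

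Since $dH=\omega\cdot d\mathbf I$, the function $H$ depends locally only on $\mathbf a\cdot\mathbf I$. Thus $\omega$ is a function of $H$, and the scaling law gives $\omega=Ce^{-H/\mathsf c}\mathbf a$.

The reduced frequency $2\pi/\mathcal T$ is a fixed integer combination of the components of $\omega$. So $\mathcal T(\mathsf h)=C'e^{\mathsf h/\mathsf c}$ locally, and by analyticity on the whole annulus. Since $H$ is bounded above, this makes $\mathcal T$ bounded, a contradiction.

Therefore $\det d\omega$ vanishes only on a null set. Off that set the frequency map is a local diffeomorphism, so almost every torus is nondegenerate and Diophantine. ∎

## References

[BB] M. Berti, P. Bolle, *A Nash–Moser approach to KAM theory*, Fields Inst. Commun. 75 (2015).

[BHM] M. Berti, Z. Hassainia, N. Masmoudi, *Time quasi-periodic vortex patches of Euler equation in the plane*, Invent. Math. 233 (2023).

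[BM] P. Buttà, C. Marchioro, *Long time evolution of concentrated Euler flows with planar symmetry*, SIAM J. Math. Anal. 50 (2018).

[CF] N. Crouseilles, E. Faou, *Quasi-periodic solutions of the 2D Euler equation*, arXiv:1203.3565.

[CW] D. Cao, G. Wang, *Global persistence of nearly radial concentrated vortices in a bounded domain*, arXiv:2609.00645.

[DPMP] J. Dávila, M. del Pino, M. Musso, S. Parmeshwar, *Global in time vortex configurations for the 2D Euler equations*, arXiv (2023).

[El] L. H. Eliasson, *Perturbations of stable invariant tori for Hamiltonian systems*, Ann. Scuola Norm. Sup. Pisa 15 (1988).

[FHM] L. Franzoi, T. Hmidi, R. Montalto, *Time-periodic vortices near translating symmetric dipole patches*, arXiv:2607.07613.

[GHH] C. García, Z. Hassainia, T. Hmidi, *Time-periodic leapfrogging vortex rings in the 3D Euler equations*, arXiv:2603.21644.

[HHM] Z. Hassainia, T. Hmidi, N. Masmoudi, *Rigorous derivation of the leapfrogging motion for planar Euler equations*, arXiv (November 2023).

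[HHR1] Z. Hassainia, T. Hmidi, E. Roulley, *Desingularization of time-periodic vortex motion in bounded domains via KAM tools*, arXiv:2408.16671.

[HHR2] Z. Hassainia, T. Hmidi, E. Roulley, *Invariant KAM tori around annular vortex patches for 2D Euler equations*, arXiv:2302.01311.

[HM] T. Hmidi, J. Mateu, *Existence of corotating and counter-rotating vortex pairs for active scalar equations*, Comm. Math. Phys. 350 (2017).

[HR] Z. Hassainia, E. Roulley, *Boundary effects on the emergence of quasi-periodic solutions for Euler equations*, arXiv (2022).

[HW] Z. Hassainia, M. Wheeler, *Multipole vortex patch equilibria for active scalar equations*, SIAM J. Math. Anal. 54 (2022).

[Kh] K. M. Khanin, *Quasi-periodic motions of vortex systems*, Physica D 4 (1982).

[Ki] S. Kida, *Motion of an elliptic vortex in a uniform shear flow*, J. Phys. Soc. Japan 50 (1981).

[Ko] A. N. Kolmogorov, *On conservation of conditionally periodic motions for a small change in Hamilton's function*, Dokl. Akad. Nauk SSSR 98 (1954).

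[Ku] S. B. Kuksin, *Hamiltonian perturbations of infinite-dimensional linear systems with an imaginary spectrum*, Funct. Anal. Appl. 21 (1987).

[LGJV] R. de la Llave, A. González, À. Jorba, J. Villanueva, *KAM theory without action-angle variables*, Nonlinearity 18 (2005).

[Li] C. C. Lim, *On singular Hamiltonians: the existence of quasi-periodic solutions and nonlinear stability*, Bull. Amer. Math. Soc. 20 (1989).

[Me] D. Meyer, *Long time confinement of multiple concentrated vortices*, arXiv (2025).

[Mo] J. Moser, *Convergent series expansions for quasi-periodic motions*, Math. Ann. 169 (1967).

[MP] C. Marchioro, M. Pulvirenti, *Vortices and localization in Euler flows*, Comm. Math. Phys. 154 (1993).

[MW] J. Marsden, A. Weinstein, *Coadjoint orbits, vortices, and Clebsch variables for incompressible fluids*, Physica D 7 (1983).

[Pö] J. Pöschel, *Integrability of Hamiltonian systems on Cantor sets*, Comm. Pure Appl. Math. 35 (1982).

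[Zb] S. Zbarsky, *From point vortices to vortex patches in self-similar expanding configurations*, Comm. Math. Phys. 388 (2021).
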